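\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\vol}{vol}

\newcounter{compte}
\theoremstyle{definition}
\newtheorem{definition}[compte]{Definition}
\theoremstyle{plain}
\newtheorem{proposition}[compte]{Proposition}
\newtheorem{lemma}[compte]{Lemma}
\newtheorem{corollary}[compte]{Corollary}
\newtheorem{theorem}[compte]{Theorem}

\title[Finsler manifolds as minimal submanifolds]{Finsler manifolds as
minimal submanifolds of normed spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that minimality for the Holmes--Thompson volume puts no local
restriction on the intrinsic geometry of a submanifold of a normed space. Every
simple Finsler manifold is isometric to a minimal submanifold of a Minkowski
space, and every closed Finsler manifold is isometric to a minimal submanifold of
a sphere in such a space. A sharp isoperimetric inequality shows that the first
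statement does not extend to the hemisphere.
\end{abstract}

\maketitle

\section{Introduction}

Submanifolds of normed spaces are the first examples of Finsler manifolds, and in
the compact case there are no others: Burago and Ivanov proved in \cite{BI1} that
every compact Finsler manifold embeds isometrically in a finite-dimensional normed
space. Much less is known about the way in which extrinsic conditions restrict the
induced metric. Throughout this paper metrics are smooth and reversible, manifolds
have dimension $k\geq2$, and a \emph{Minkowski space} is a finite-dimensional
normed space whose unit sphere is smooth with positive curvature. A submanifold
is \emph{minimal} if it is a critical point of the Holmes--Thompson volume
\cite{HT,AT}.

In Euclidean geometry, the problem of recognizing the metrics of minimal
submanifolds goes back to Ricci (see \cite{CO}). Several results bear on its
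Finsler counterpart. Burago and Ivanov showed in \cite{BI3} that saddle surfaces
in Minkowski spaces have no conjugate points, although every Finsler surface is
locally isometric to a saddle surface. Berck proved in \cite{Be} that totally
geodesic submanifolds are minimal. In infinite dimension, a step in the boundary
rigidity theorem of \cite{BI2} is that the boundary distance representation of a
simple Riemannian manifold is a minimal surface in $L^\infty$, for an auxiliary
Riemannian structure on that space (see also \cite{I1}). As far as we know, it has
remained undecided, even locally and for surfaces, which metrics are carried by
minimal submanifolds of Minkowski spaces or of their spheres.

We answer the local question completely, as well as the global question for
closed submanifolds of spheres.

\medskip
\noindent{\bf Theorem A.} {\it Every simple Finsler manifold is isometric to an
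embedded minimal submanifold of a Minkowski space. In particular, every Finsler
manifold is locally isometric to such a submanifold.}

\medskip
\noindent{\bf Theorem B.} {\it Let $M$ be a closed Finsler manifold. For every
sufficiently small $R>0$ there is a Minkowski space whose sphere of radius $R$
contains an embedded minimal submanifold isometric to $M$.}

\medskip
Both statements fail badly if the norm is required to be Euclidean, even for
Riemannian $M$. By the Gauss equation, a minimal submanifold of a Euclidean space
has nonpositive Ricci curvature. By Takahashi's theorem \cite{Ta}, the coordinates
of a minimal submanifold of a round sphere of radius $R$ are Laplace
eigenfunctions with eigenvalue $k/R^2$. This leaves a discrete set of radii, and
none at all when the spectrum is simple.

Some global restrictions do survive in normed spaces. We prove that a compact
minimal submanifold of a Minkowski space whose boundary lies in a ball of radius
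$R$ satisfies
$$
\vol(M)<\frac{2\epsilon_{k-1}}{k\,\epsilon_k}\,R\,\vol(\partial M),
$$
where $\epsilon_k$ is the volume of the Euclidean unit $k$-ball. Theorem A shows
that the constant is optimal. It follows that a spherical cap can be realized as a
minimal submanifold exactly when it is smaller than a hemisphere. We do not
characterize all the realizable compact manifolds with boundary, and we give no
bound on the dimension of the ambient space.

In the proofs, the embedding is simply a Veronese map and the unknown is the norm.
The mean curvature is the average over the unit tangent vectors of the curvature
of geodesics. It therefore depends only on the supporting functionals of the
ambient unit ball at those vectors, and it depends on them \emph{linearly}. Seen
on $M$, these functionals form a family of $1$-Lipschitz functions. We construct
a suitable family intrinsically, make it finite-dimensional without disturbing the
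linear equations, and then fit a convex body to it.

Section 2 recalls the first variation formula. Section 3 explains how to pass from
families of functions to norms. Theorem B is proved in Section 4. The last section
contains the proof of Theorem A, followed by the isoperimetric inequality and the
example of spherical caps.

\section{Volume and first variation}

\subsection{The Holmes--Thompson volume}
Let $(M,F)$ be a Finsler manifold, $F^*$ the dual metric, and $\pi\colon SM\to M$
the unit tangent bundle. We write $\xi=(x,v)$ for a point of $SM$, $-\xi=(x,-v)$,
and $\gamma_\xi$ for the geodesic with initial velocity $\xi$. A map on $SM$ is
\emph{odd} if it changes sign under $\xi\mapsto-\xi$. The Legendre transform
$p_\xi=\partial_vF(x,v)$ is the unique unit covector with $p_\xi(v)=1$. The
Hilbert form $\alpha=p_\xi\circ d\pi$ is a contact form whose Reeb field $X$
generates the geodesic flow. This flow therefore preserves the measure
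$$
\mu=\frac1{k!\,\epsilon_k}\,\bigl|\alpha\wedge(d\alpha)^{k-1}\bigr|.
$$

\begin{definition}
The \emph{Holmes--Thompson volume} of $(M,F)$ is the measure $\vol=\pi_*\mu$.
\end{definition}

In local coordinates $\mu=dx\,d\mu_x$, where $\epsilon_k\mu_x$ is the cone measure
on the boundary of the dual unit ball $B_x^*$, carried to $S_xM$ by the Legendre
transform. The measure $\mu_x$ is smooth and positive. Its total mass is
$\sigma(x)=|B_x^*|/\epsilon_k$, and $\vol=\sigma\,dx$. Repeated indices are summed.

\begin{lemma}\label{basic}
Let $F_t$ be a smooth family of metrics with $F_0=F$, let a dot denote the
derivative at $t=0$, and let $\varphi\in C^\infty(SM)$. Then
\begin{align}
\dot\sigma(x)&=k\int_{S_xM}\dot F\,d\mu_x,\label{var}\\
k\int_{S_xM}p_\xi(Z)\,v\,d\mu_x&=\sigma(x)\,Z\qquad(Z\in T_xM),\label{iso}\\
\int_{S_xM}X\varphi\,d\mu_x&=\frac{\partial}{\partial x^i}
\int_{S_xM}v^i\varphi\,d\mu_x.\label{div}
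\end{align}
\end{lemma}

\begin{proof}
The norm $F(x,\cdot)$ is the support function of $B_x^*$, and \eqref{var} is
Minkowski's formula for the derivative of the volume of a convex body. Applied to
$F_t(v)=F(v+tLv)$, with $L$ linear, it gives
$\sigma\operatorname{tr}L=k\int p_\xi(Lv)\,d\mu_x$, which is \eqref{iso}. Finally,
if $\theta$ has compact support in a chart of the interior of $M$, the invariance
of $\mu$ gives
$\int(\theta\circ\pi)\,X\varphi\,d\mu=-\int\varphi\,v^i\partial_i\theta\,d\mu$.
This is \eqref{div}.
\end{proof}

\subsection{The mean curvature covector}
Let $\Phi\colon M\to V$ be an isometric immersion into a Minkowski space, so that
$\|d\Phi(\xi)\|=1$ on $SM$. Denote by $P_\xi\in V^*$ the differential of the norm
at $d\Phi(\xi)$. The expression of the mean curvature as an integral over unit
tangent spheres is known, see \cite{Be,HS}. We need it in the following form.

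\begin{proposition}\label{first}
Let $Y\colon M\to V$ have compact support in the interior of $M$. The first
variation of volume in the direction $Y$ is $\int_MH_x(Y(x))\,d\vol$, where
$$
H_x=-\frac{k}{\sigma}\int_{S_xM}XP\,d\mu_x
=-\frac{k}{\sigma}\,\frac{\partial}{\partial x^i}\int_{S_xM}v^iP_\xi\,d\mu_x
\ \in V^*.
$$
\end{proposition}

\begin{proof}
The metrics induced by $\Phi+tY$ satisfy $\dot F(\xi)=P_\xi(v^i\partial_iY)$.
Apply \eqref{var}, integrate by parts and use \eqref{div}.
\end{proof}

Thus $\Phi$ is minimal in $V$ if and only if $H=0$. If $\Phi(M)$ lies in a sphere
of $V$, it is minimal in that sphere if and only if each $H_x$ vanishes on the
tangent hyperplane of the sphere at $\Phi(x)$.

\section{Supporting families}

We shall use several times the following consequence of compactness.

\smallskip
\noindent$(*)$ {\it Let $\varphi_0\geq0$ and $\varphi_1$ be continuous functions
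on a compact space, with $\varphi_1>0$ wherever $\varphi_0=0$. Then
$\varphi_0+\varepsilon\varphi_1>0$ for all small $\varepsilon>0$.}

\smallskip
\noindent It applies to compact families of quadratic forms by restriction to unit
vectors.

\subsection{Extension lemma}
Let $A$ be a compact manifold. It may have boundary, and components of different
dimensions. Let $\rho$ be an auxiliary Riemannian distance on $A$, truncated at
$1$.

\begin{definition}
A smooth function $e$ on $A\times A$ is a \emph{gap function} if it vanishes on
the diagonal and $e\geq c\rho^2$ for some $c>0$.
\end{definition}

Equivalently, $e$ is positive off the diagonal, and each function $e(a,\cdot)$ has
zero $1$-jet and positive definite Hessian at $a$. This property persists under
$C^2$-small perturbations whose $1$-jet vanishes along the diagonal.

The next lemma is a centrally symmetric variant of Ghomi's extension theorem for
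strictly convex submanifolds \cite{Gh}. Similar extensions of norms appear in
\cite{BI1,BI3}. We include a proof.

\begin{lemma}[Extension lemma]\label{ext}
Let $V$ be a finite-dimensional vector space. Let $u\colon A\to V$ and
$P\colon A\to V^*$ be smooth maps which both change sign under some involution of
$A$. If $e(a,b)=1-P_a(u_b)$ is a gap function, there is a Minkowski norm on $V$
which, at every point $u_a$, has value $1$ and differential $P_a$.
\end{lemma}

\begin{proof}
In a chart of $A$ we have $P(u)=1$, $P(du)=0$, and $P(d^2u(w,w))<0$ for $w\ne0$.
Differentiating the second identity gives $dP(w)(du(w))=-P(d^2u(w,w))>0$, so $u$
is an immersion. It is injective because $u_a=u_b$ implies $e(a,b)=0$. Hence
$\Sigma=u(A)$ is a compact submanifold and $P$ is a conormal field along it. Fix
a Euclidean norm $|\cdot|$ on $V$.

Using submanifold charts and a partition of unity, choose smooth functions $Q_0$
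and $N\geq0$ on $V$, both vanishing on $\Sigma$, such that $dQ_0(u_a)=P_a$ and the
Hessian of $N$ along $\Sigma$ has kernel exactly $T\Sigma$. Since $Q_0\circ u=0$,
the Hessian of $Q_0$ on $T\Sigma$ is $-P(d^2u)$, which is positive definite. By
$(*)$, the function $Q_1=Q_0+\Lambda N$ has positive definite Hessian along
$\Sigma$ for a large constant $\Lambda$. Set
$$
D(q,q')=Q_1(q')-Q_1(q)-dQ_1(q)(q'-q).
$$
By Taylor's formula there are $r,c_1>0$ such that $D(q,q')\geq c_1|q-q'|^2$
whenever $q$ is within $r$ of $\Sigma$ and $|q-q'|\leq r$. On the other hand
$D(u_a,u_b)=e(a,b)$, so $D$ has a positive lower bound on the pairs of points
close enough to $\Sigma$ with $|q-q'|\geq r$. We obtain a compact neighbourhood
$U$ of $\Sigma$ and $c>0$ such that $D(q,q')\geq c|q-q'|^2$ on $U\times U$.
Consequently
$$
Q_2(q')=\max_{q\in U}\bigl(Q_1(q)+dQ_1(q)(q'-q)+c|q'-q|^2\bigr),\qquad q'\in V,
$$
coincides with $Q_1$ on $U$, and $Q_2-c|\cdot|^2$ is convex.

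Let $Q_3$ be a mollification of $Q_2$. Its Hessian is at least $2c$. Let $\theta$
be a smooth cutoff equal to $1$ near $\Sigma$ and supported in the interior of
$U$. For a fine enough mollification, $\theta(Q_2-Q_3)$ is $C^2$-small, so the
smooth function $Q_4=Q_3+\theta(Q_2-Q_3)$ has Hessian at least $c$. The same holds
for its even part $Q(q)=\frac12(Q_4(q)+Q_4(-q))$. The symmetry of $u$ and $P$
gives $Q(u_a)=0$ and $dQ(u_a)=P_a$, and strict convexity gives $Q(0)<0$. Hence
$\{Q\leq0\}$ is the unit ball of a Minkowski norm. The differential of this norm
at $u_a$ is proportional to $P_a$ and takes the value $1$ on $u_a$, so it equals
$P_a$.
\end{proof}

\subsection{Families of functions}
Let $M$ be a compact Finsler manifold. We regard a smooth function $f$ on
$SM\times M$ as a family of functions $f_\xi$ on $M$. The differential $df_\xi$
is taken in the second variable $y$, whereas $X$ acts on the first variable.

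\begin{definition}
A \emph{supporting family} is a smooth family $f$, odd in $\xi$, such that
$1-df_\xi(\eta)$ is a gap function on $SM\times SM$.
\end{definition}

A supporting family remains so after an odd $C^3$-small perturbation whose
$2$-jet vanishes along $\{y=\pi(\xi)\}$.

Fix a smooth embedding $M\subset\R^m$. A smooth family of functions on $M$ is
\emph{polynomial} if it takes its values in the space $E$ of restrictions to $M$
of polynomials of degree at most $n$, for some $n\geq2$. We then put
\begin{equation}\label{veronese}
V=E^*,\qquad \Phi\colon M\to V,\qquad \Phi(y)(\varphi)=\varphi(y).
\end{equation}
The map $\Phi$ is an embedding, and $V^*=E$.

\begin{proposition}\label{realize}
If $f$ is a polynomial supporting family, there is a Minkowski norm on $V$ for
which $\Phi$ is isometric and $P_\xi=f_\xi$.
\end{proposition}

\begin{proof}
Apply the extension lemma to $A=SM$, $u_\xi=d\Phi(\xi)$ and $P_\xi=f_\xi$, noting
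that $P_\xi(u_\eta)=df_\xi(\eta)$.
\end{proof}

\begin{lemma}\label{poly}
Let $A$ be a compact manifold, $x\colon A\to M$ a smooth map, $f$ a smooth
function on $A\times M$, and $r,s\geq0$ integers. Then $f$ is a $C^r$-limit of
polynomial families having the same $s$-jet as $f$ along $\{y=x(a)\}$.
\end{lemma}

\begin{proof}
Extend $f$ smoothly to $A\times\R^m$. By the Weierstrass theorem, approximate it
in $C^{r+s}$, over a large cube of $\R^m$, by a function $f'$ which is polynomial
in $y$. Then add to $f'(a,\cdot)$ the Taylor polynomial of degree $s$ of
$(f-f')(a,\cdot)$ at $x(a)$. This correction is $C^r$-small. The remaining error
is smooth and $O(|y-x(a)|^{s+1})$, so its $s$-jet in all variables vanishes along
$\{y=x(a)\}$.
\end{proof}

When $A=SM$, $x=\pi$ and $f$ is odd, we keep the approximations odd by taking
their odd parts.

\section{Minimal embeddings in spheres}

In a sphere the mean curvature need not vanish. It has to support the ball at
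$\Phi(x)$, which is an open condition once the $2$-jets are right. We obtain it
from functions concentrated at scale $R$.

\begin{proposition}\label{bumps}
Let $M$ be closed. For every small $R>0$ there is a supporting family $f$ such
that, with $g_\xi=-Xf_\xi$, $x=\pi(\xi)$ and some $c>0$,
\begin{enumerate}
\item $|f_\xi|<R$;
\item $g_\xi(x)=1$ and $-1<g_\xi(y)\leq1-c\rho(x,y)^2$ for all $y$;
\item $R\,F^*(dg_\xi)<1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take an auxiliary Riemannian metric, with norm $|\cdot|$ and exponential map
$\exp$. Let $F^x(z,w)$ be the expression of $F$ in the chart
$z=\exp_x^{-1}y\in T_xM$. For $\xi=(x,v)$ write $p=p_\xi$ and
$\beta=\partial_zF^x(0,v)$, and set
$$
a_\xi(z)=p(z)+\beta(z)p(z)-\tfrac12\beta(v)p(z)^2.
$$
This is odd in $\xi$, and $d^2a_\xi(v,\cdot)=\beta$.

Choose a smooth $\psi\colon[0,\infty)\to[0,1]$ with $\psi(s)=1-s$ near $0$,
$\psi<1$ on $(0,\infty)$ and $\psi=0$ on $[1,\infty)$. For $\zeta\in T_xM$ put
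$\chi(\zeta)=\psi(\tau^2|\zeta|^2)$, where $\tau\in(0,1)$ will be fixed below.
With constants $C$ independent of $\tau$ and $\xi$, we have
$|d\chi|\leq C\tau\sqrt{1-\chi}$ and $|d^2\chi|\leq C\tau^2$. When $R/\tau$ is
small we may define
$$
f_\xi(y)=R\,\tanh\bigl(a_\xi(z)/R\bigr)\,\chi(z/R),
$$
extended by zero. This family is smooth and odd, and it satisfies (1). At $y=x$,
\begin{equation}\label{jets}
f_\xi=0,\qquad df_\xi=p_\xi,\qquad d^2f_\xi(v,\cdot)=\partial_xF(x,v).
\end{equation}
The last two identities say that $F-df_\xi$, as a function on $TM$, is critical at
$\xi$. They therefore hold in every chart. Differentiate the first two identities
along the geodesic flow in a fixed chart. Using the third one and the
Euler--Lagrange equation $Xp_\xi=\partial_xF$, we find that at $y=x$
\begin{equation}\label{gjets}
g_\xi=1,\qquad dg_\xi=0.
\end{equation}

Now substitute $z=R\zeta$. The function $R^{-1}f_\xi(\exp_xR\zeta)$ is smooth in
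$(\xi,\zeta,R)$ up to $R=0$, where it equals
$$
b_\xi(\zeta)=\tanh(p(\zeta))\,\chi(\zeta).
$$
For fixed $y$ we have $Xz=-v+O(|z|)$ in a local trivialization of $TM$. By the
chain rule, $g_\xi(\exp_xR\zeta)$ is then also smooth up to $R=0$, where it equals
the directional derivative $\partial_vb_\xi(\zeta)=db_\xi(\zeta)(v)$. All these
functions vanish for $|\zeta|\geq1/\tau$.

We estimate the limits in the norm $F_x^*=F^*(x,\cdot)$. With $T=\tanh p(\zeta)$,
$$
1-F_x^*(db_\xi)\geq1-\chi+T^2\chi-C\tau|T|\sqrt{1-\chi},
$$
and $1-\chi+T^2\chi\geq\max(1-\chi,T^2)$. Moreover
$d(\partial_vb_\xi)=\tanh''(p(\zeta))\,\chi\,p+O(\tau)$, and $|\tanh''|<0.8$. We
may therefore fix $\tau$ so small that, for all $\xi$ and $\zeta$,
\begin{equation}\label{model}
|\partial_vb_\xi|\leq F_x^*(db_\xi)\leq1-\tfrac12(1-\chi),\qquad
F_x^*\bigl(d(\partial_vb_\xi)\bigr)\leq0.9.
\end{equation}
The second estimate gives (3) for small $R$.

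By the first estimate, both $\partial_vb_\xi$ and $F^*_x(db_\xi)$ attain their
maximum $1$ only at $\zeta=0$, with negative definite Hessian, and
$\partial_vb_\xi>-1$. As functions of $\zeta$, $g_\xi$ and $F^*(df_\xi)$ converge
to them uniformly as $R\to0$, and in $C^2$ near $\zeta=0$, uniformly in $\xi$. By
\eqref{gjets} and \eqref{jets}, they have value $1$ and a critical point at
$\zeta=0$. Here we use that $\partial_pF^*=v$ and $\partial_xF^*=-\partial_xF$ at
$p_\xi$. For small $R$ this proves (2), together with
$F^*(df_\xi(y))\leq1-c\rho(x,y)^2$.

Finally, for $\eta\in S_yM$,
$$
1-df_\xi(\eta)=\bigl[1-F^*(df_\xi(y))\bigr]
+\bigl[F^*(df_\xi(y))-df_\xi(\eta)\bigr].
$$
Both brackets are nonnegative, and they vanish together only at $\eta=\xi$. At that
point the Hessian of the first is positive on nonvertical vectors. The Hessian of
the second is positive on nonzero vertical vectors, by the strong convexity of $F$.
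Hence $f$ is a supporting family.
\end{proof}

\begin{proof}[Proof of Theorem B]
By Lemma \ref{poly} with $r=3$ and $s=2$, we may assume that the family of
Proposition \ref{bumps} is polynomial. Indeed, the approximation changes $g$ by a
$C^2$-small function with zero $1$-jet along $\{y=x\}$, so all the stated
properties persist. Let $E$, $V$ and $\Phi$ be as in \eqref{veronese}, and put
$$
G_x=\frac1{\sigma(x)}\int_{S_xM}g_\xi\,d\mu_x\ \in E.
$$
Being an average of the $g_\xi$, the function $G_x$ satisfies (2) and (3).

Let $A=SM\sqcup M_+\sqcup M_-$, where $M_\pm$ are two copies of $M$. Consider the
involution which sends $\xi$ to $-\xi$ and exchanges the two copies, and define
$$
u_\xi=d\Phi(\xi),\quad P_\xi=f_\xi,\qquad
u_{x_\pm}=\pm\Phi(x)/R,\quad P_{x_\pm}=\pm R\,G_x.
$$
On $SM\times SM$ and on $M_\pm\times M_\pm$, the function $1-P_a(u_b)$ equals
$1-df_\xi(\eta)$ and $1-G_x(y)$ respectively, and these are gap functions. On the
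rest of $A\times A$ it equals one of
$$
1\pm f_\xi(y)/R,\qquad 1\pm R\,dG_x(\eta),\qquad 1+G_x(y),
$$
which are positive by (1), (3) and (2).

The extension lemma now gives a Minkowski norm for which $\Phi$ is isometric,
$\|\Phi(x)\|=R$, and the tangent hyperplane of the sphere at $\Phi(x)$ is
$\ker G_x$. By Proposition \ref{first}, $H_x=kG_x$. Hence $\Phi$ is minimal in the
sphere.
\end{proof}

\section{Minimal embeddings of simple manifolds}

A Finsler metric on a closed Euclidean ball $M\subset\R^k$, centred at the origin,
is \emph{simple} if the boundary is strictly convex, any two points are joined by
a unique geodesic, and there are no conjugate points. We use the standard
properties of such metrics (see \cite{I1,I2}). Geodesics minimize length, those
through interior points reach the boundary transversally, and the distance $d_F$ is
smooth off the diagonal. Also, simplicity is an open condition in the $C^\infty$
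topology. It follows that small coordinate balls in any Finsler manifold are
simple. It also follows that $F$ extends to a simple metric on a larger concentric
ball $M^+$, whose interior we denote by $\Omega$.

This time the mean curvature has to vanish. In view of Proposition \ref{first} we
make the following definition.

\begin{definition}
The \emph{moment} of a family $f$ is
$W[f](x,y)=\int_{S_xM}f_\xi(y)\,v\,d\mu_x\in\R^k$. The family is \emph{balanced}
if $\partial W^i[f]/\partial x^i=0$.
\end{definition}

For $\xi\in S\Omega$, let $\xi^-,\xi^+\in\partial M^+$ be the initial and final
points of the maximal geodesic $\gamma_\xi$. For $y\in\Omega$ set
$$
f^0_\xi(y)=\tfrac12\bigl(d_F(\xi^-,y)-d_F(\xi^+,y)\bigr).
$$
This family is smooth and odd. Since $Xf^0=0$, it is balanced by \eqref{div}. It
falls short of being a supporting family only in the direction of the flow.

\begin{lemma}\label{zero}
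The function $e_0(\xi,\eta)=1-df^0_\xi(\eta)$ is nonnegative, and it vanishes
exactly when $\eta$ is a velocity vector of $\gamma_\xi$. The Hessian of
$e_0(\xi,\cdot)$ at $\xi$ has kernel $\R X$.
\end{lemma}

\begin{proof}
Let $q^-$ and $q^+$ be the differentials of $d_F(\xi^-,\cdot)$ and
$-d_F(\xi^+,\cdot)$. They are fields of unit covectors, and
$$
2e_0(\xi,\eta)=\bigl(1-q^-(\eta)\bigr)+\bigl(1-q^+(\eta)\bigr).
$$
The function $1-q^\pm$ is nonnegative on $S\Omega$ and vanishes exactly on the
section $\Gamma^\pm=\{\eta:\eta^\pm=\xi^\pm\}$. By strong convexity its Hessian
along $\Gamma^\pm$ is positive on nonzero vertical vectors, so its kernel is
$T\Gamma^\pm$.

The uniqueness of geodesics shows that $\Gamma^-\cap\Gamma^+$ is the orbit of
$\xi$. A vector of $T_\xi\Gamma^-\cap T_\xi\Gamma^+$ defines a Jacobi field along
$\gamma_\xi$ whose normal component vanishes at both ends. In the absence of
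conjugate points this component is zero, so the vector is a multiple of $X$.
\end{proof}

The main point is that the degeneracy can be removed without changing the moment.

\begin{proposition}\label{cubic}
There is a smooth odd family $\delta$ on $S\Omega\times\Omega$ such that
$$
\delta_\xi(y)=O(|y-x|^3),\qquad \delta_\xi(\gamma_\xi(t))=t^3,\qquad W[\delta]=0.
$$
\end{proposition}

\begin{proof}
Put $a=a(\xi,y)=f^0_\xi(y)-f^0_\xi(x)$. By the triangle inequality, $a$ belongs to
the interval $[-d_F(x,\xi^-),d_F(x,\xi^+)]$ on which $\gamma_\xi$ is defined. Set
$$
w(\xi,y)=\int_0^1\dot\gamma_\xi(sa)\,ds\ \in\R^k.
$$
This vector depends smoothly on $(\xi,y)$ and is odd in $\xi$. It never vanishes,
because $w=v$ when $a=0$, while $aw=\gamma_\xi(a)-x\ne0$ otherwise. If
$y=\gamma_\xi(t)$, then $a=t$ and $y-x=tw$.

Let $\mathcal S$ be the Euclidean space of symmetric $3$-tensors on $\R^k$. It
suffices to find a smooth map $C(\xi,y)\in\mathcal S$, odd in $\xi$, such that
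\begin{equation}\label{tensor}
\langle C,w^{\otimes3}\rangle=1,\qquad
\int_{S_x\Omega}v^iC\,d\mu_x=0\quad(1\leq i\leq k).
\end{equation}
Indeed, $\delta_\xi(y)=\langle C(\xi,y),(y-x)^{\otimes3}\rangle$ then has all the
required properties.

Let $\Pi=\Pi(\xi,y)$ be the orthogonal projection of $\mathcal S$ onto the
hyperplane orthogonal to $w^{\otimes3}$. It is even in $\xi$. We look for $C$ in
the form
$$
C=|w|^{-6}w^{\otimes3}-\Pi\,T(v),
$$
where $T\colon\R^k\to\mathcal S$ is a linear map depending only on $(x,y)$. Such a
$C$ is odd and satisfies the first condition in \eqref{tensor}. The second
condition is a square linear system for $T$, with coefficients smooth in $(x,y)$.
Its matrix is that of the quadratic form
$$
T\longmapsto\int_{S_x\Omega}|\Pi\,T(v)|^2\,d\mu_x.
$$
It remains to show that this form is positive definite.

Suppose that it vanishes at $T$. Then $T(v)\in\R\,w^{\otimes3}$ for every unit
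vector $v$, so the image of $T$ consists of cubes. The sum of the cubes of two
independent vectors is not a cube, so $T$ has rank at most one. If $T\neq0$, we
can write $T(v)=\lambda(v)\,w_0^{\otimes3}$ with a nonzero linear form $\lambda$
and $w_0\ne0$. Then $w\in\R w_0$ wherever $\lambda(v)\neq0$, and hence on all of
$S_x\Omega$ by continuity. But this sphere is connected, so an odd continuous map
from it to a line must vanish somewhere. This contradiction shows that $T=0$.
\end{proof}

\begin{corollary}\label{strict}
For all small $\varepsilon>0$, the restriction of $f^1=f^0-\varepsilon\delta$ to
$SM\times M$ is a balanced supporting family.
\end{corollary}

\begin{proof}
The family is odd, and it is balanced because $W[f^1]=W[f^0]$. We have
$1-df^1_\xi(\eta)=e_0+\varepsilon e_1$, where $e_1(\xi,\eta)=d\delta_\xi(\eta)$.
The function $e_1$ has zero $1$-jet along the diagonal, and
$e_1(\xi,\dot\gamma_\xi(t))=3t^2$.

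By Lemma \ref{zero} and $(*)$ applied to the Hessians, there are
$\varepsilon_0,c>0$ and an open neighbourhood $\mathcal U$ of the diagonal of
$SM\times SM$ on which $e_0+\varepsilon_0e_1\geq c\rho^2$. Since $e_0\geq0$, we
have $e_0+\varepsilon e_1\geq(\varepsilon/\varepsilon_0)\,c\rho^2$ on the same
neighbourhood for every $\varepsilon\leq\varepsilon_0$. On the compact complement
of $\mathcal U$, the function $e_1$ is positive wherever $e_0$ vanishes. A second
application of $(*)$ ends the proof.
\end{proof}

We can now prove Theorem A, in a slightly more precise form.

\begin{theorem}\label{main}
Let $M$ be a simple Finsler manifold and let $0<\kappa<1$. There are a Minkowski
space $V$ and a minimal isometric embedding $\Phi\colon M\to V$ such that
$$
\kappa\,d_F(x,y)\leq\|\Phi(x)-\Phi(y)\|\leq d_F(x,y)\qquad(x,y\in M).
$$
\end{theorem}

\begin{proof}
Let $f^1$ be given by Corollary \ref{strict}. We must make it polynomial while
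keeping it balanced. Its moment $W=W[f^1]$ is divergence free in $x$. Hence
$W^i=\partial B^{ij}/\partial x^j$, where
$$
B^{ij}(x,y)=\int_0^1t^{k-2}\bigl(x^jW^i(tx,y)-x^iW^j(tx,y)\bigr)\,dt
$$
is smooth and antisymmetric in $i,j$.

Lemma \ref{poly} provides an odd polynomial family $\tilde f$ which is $C^3$-close
to $f^1$ and has the same $2$-jet along $\{y=x\}$. It also provides an
antisymmetric $\tilde B$, polynomial in $y$, which is $C^4$-close to $B$ and has
the same $3$-jet along the diagonal. The discrepancy
$$
Z^i=\frac{\partial\tilde B^{ij}}{\partial x^j}-W^i[\tilde f]
=\frac{\partial(\tilde B-B)^{ij}}{\partial x^j}-W^i[\tilde f-f^1]
$$
is polynomial in $y$ by the first expression. By the second, it is $C^3$-small and
has zero $2$-jet along the diagonal. Therefore, if the approximations are good
enough,
$$
f_\xi(y)=\tilde f_\xi(y)+\frac{k}{\sigma(x)}\,p_\xi\bigl(Z(x,y)\bigr)
$$
is a polynomial supporting family. By \eqref{iso},
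$$
W^i[f]=W^i[\tilde f]+Z^i=\frac{\partial\tilde B^{ij}}{\partial x^j},
$$
and this is divergence free because $\tilde B$ is antisymmetric. Proposition
\ref{realize} gives an isometric embedding $\Phi$ with $P_\xi=f_\xi$, and
Proposition \ref{first} gives $H=0$.

The upper bound on distances holds because $\Phi$ preserves the length of curves.
For the lower bound, we may take $f$ so close to $f^0$ in $C^1$ that
$df_\xi(\dot\gamma_\xi)\geq\kappa$ along every geodesic of $M$. If $\gamma_\xi$
joins $x$ to $y$, then
$\|\Phi(y)-\Phi(x)\|\geq f_\xi(y)-f_\xi(x)\geq\kappa\,d_F(x,y)$.
\end{proof}

\noindent Remark. The function $y\mapsto-|y-y_0|^2$ belongs to $E=V^*$, so every
point of $\Phi(M)$ is the strict maximum of a linear functional. These minimal
submanifolds are therefore not saddle, and they do not lie in the convex hull of
their boundary.

We end with the global obstruction announced in the introduction.

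\subsection{An isoperimetric inequality}
Isoperimetric inequalities for anisotropic minimal submanifolds are known under
various assumptions, with constants that depend on the integrand or on the ambient
dimension (see \cite{OM,FT,DGPR}). The following one involves only $k$. Its proof
computes the flux of the geodesic flow through the boundary, as in Santal\'o's
formula.

\begin{theorem}\label{linear}
Let $\Phi$ be a minimal isometric immersion into a Minkowski space of a compact
$k$-dimensional Finsler manifold $M$ with nonempty boundary. If $\Phi(\partial M)$
lies in a closed ball of radius $R$, then
$$
\vol(M)<\frac{2\epsilon_{k-1}}{k\,\epsilon_k}\,R\,\vol(\partial M).
$$
In particular, if $k=2$ and $\partial M$ is connected of length $L$, then
$\vol(M)<L^2/2\pi$.
\end{theorem}

\begin{proof}
Put the centre of the ball at the origin, and let
$\varphi(\xi)=P_\xi(\Phi(x))$. Then $X\varphi=1+(XP)(\Phi(x))$. The last term has
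zero integral over each fibre, because $H=0$. Since
$i_X(\alpha\wedge(d\alpha)^{k-1})=(d\alpha)^{k-1}$, Stokes' theorem gives
$$
\vol(M)=\int_{SM}X\varphi\,d\mu
\leq\frac1{k!\,\epsilon_k}\int_{\partial SM}|\varphi|\,\bigl|(d\alpha)^{k-1}\bigr|.
$$
The map $\xi\mapsto p_\xi|_{T\partial M}$ sends the set of inward unit vectors
diffeomorphically onto the open unit co-ball bundle of $\partial M$, and likewise
the set of outward unit vectors. It pulls the canonical $1$-form back to $\alpha$.
Hence
$$
\int_{\partial SM}\bigl|(d\alpha)^{k-1}\bigr|
=2\,(k-1)!\,\epsilon_{k-1}\vol(\partial M).
$$
On $\partial SM$ we have $|\varphi|\leq R$. As $\varphi$ is odd, it vanishes
somewhere on every fibre, so $|\varphi|<R$ on a nonempty open set. This proves the
strict inequality.

For the last statement, take two points that divide the closed curve
$\Phi(\partial M)$ into arcs of equal length. The curve lies in the ball of radius
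$L/4$ centred at their midpoint, and the inequality with $k=2$ and $R=L/4$ reads
$\vol(M)<L^2/2\pi$.
\end{proof}

Creutz proved in \cite{Cr} that a closed curve of length $L$ in a Banach space
bounds \emph{some} disc of area at most $L^2/2\pi$. Theorem \ref{linear} gives
this bound for \emph{every} minimal surface spanning the curve in a Minkowski
space, whatever its topology and whether or not it minimizes area.

\subsection{Spherical caps}
Let $M_r$ be a closed ball of radius $r\in(0,\pi)$ in the round unit sphere $S^k$.

\begin{corollary}
The cap $M_r$ admits a minimal isometric immersion into some Minkowski space if
and only if $r<\pi/2$. Both constants in Theorem \ref{linear} are optimal.
\end{corollary}

\begin{proof}
For $r<\pi/2$ the cap is simple, and Theorem \ref{main} applies. An isometric
immersion maps $M_r$ into the ball of radius $r$ about the image of its centre. For
the hemisphere,
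$$
\vol(M_{\pi/2})=\tfrac12(k+1)\epsilon_{k+1}=\pi\epsilon_{k-1},\qquad
\vol(\partial M_{\pi/2})=k\epsilon_k.
$$
With $R=\pi/2$, the two sides of the strict inequality of Theorem \ref{linear} are
therefore equal. So the hemisphere has no minimal isometric immersion, and neither
has any larger cap, since it contains a hemisphere.

The same computation shows that, for the embeddings of $M_r$ given by Theorem
\ref{main} and $R=r$, the ratio of the two sides tends to $1$ as $r$ increases to
$\pi/2$. For $k=2$ the area and the boundary length of $M_r$ both tend to $2\pi$,
so the constant $1/2\pi$ is optimal as well.
\end{proof}

\end{document}
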